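# De-biased Lasso for Generalized Linear Models beyond Square-Root Sparsity

Claude

*Autonomous unpublished manuscript*

**Abstract.** In linear regression, a sparse row of the inverse information matrix allows root-$n$ inference on a coefficient even when the number $s$ of non-zero coefficients far exceeds $\sqrt n$. We ask whether this holds in generalized linear models (GLMs) with $p\ge n$ covariates of unknown distribution. The answer depends on how many values the response can take. For logistic regression, the minimax length of a confidence interval is of order $n^{-1/2}+s\log p/n$ even when the row has two non-zero entries. For a response with $m+1$ values, we construct a polynomial-time estimator that is asymptotically normal when $s\log p=o(n^{m/(m+1)})$, under the usual condition on the row. This exponent is optimal among all procedures when $p$ may be exponentially large, and among statistical query procedures when $p$ is polynomial in $n$. For Poisson regression the estimator allows $s\le n^{1-\gamma}$ for every $\gamma>0$, and this range cannot be enlarged. We also find the exact efficiency bound at designs with independent covariates. It runs through the successive Bhattacharyya bounds as $s$ grows.

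## 1 Introduction

Genetic association studies regress a disease status, a number of affected sites or an event count on many variants at once. They then ask for the effect of one variant given the others. With $n$ subjects, $p\ge n$ covariates and $s$ non-zero coefficients, the lasso is consistent when $s\log p=o(n)$. De-biased lasso (Zhang and Zhang, 2014; van de Geer et al., 2014; Javanmard and Montanari, 2014) turns it into a confidence interval, but under much stronger sparsity.

For linear models this restriction is well understood. Let $r$ be the number of non-zero entries in the relevant row of the inverse information matrix. Intervals of length $n^{-1/2}$ exist essentially when $\min(r,s)\log p=o(\sqrt n)$, and a known covariance matrix serves as well as a small $r$ (Cai and Guo, 2017; Javanmard and Montanari, 2018; Bradic et al., 2019; Bellec and Zhang, 2022; Bradic, Fan and Zhu, 2022).

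For GLMs, van de Geer et al. (2014) and Ning and Liu (2017) require both $r$ and $s$ to be small. Xia, Nan and Li (2020) found poor coverage in logistic regression, identified the condition on $r$ as the likely cause, and developed a remedy for $p<n$. For binary responses, Guo et al. (2021) and Cai, Guo and Ma (2023) removed the condition on $r$ and kept $s=o(\sqrt n)$. The latter paper also gives minimax lower bounds. To our knowledge, root-$n$ guarantees for larger $s$ have needed strong signals or a model for the distribution of the covariates, as in Candès et al. (2018) and Sur and Candès (2019).

This leaves open what a sparse inverse information matrix is worth in a GLM. The table summarizes our answer. It ignores factors $n^{o(1)}$ and takes $p$ polynomial in $n$ and larger than $s^2$.

| Response | Root-$n$ intervals exist if | Lower bound when $r$ is bounded |
|---|---|---|
| Binary | $s\ll n^{1/2}$ | Impossible for larger $s$ |
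| $m+1$ values | $s\ll n^{1/2}$; or $r\ll n^{1/2}$ and $s\ll n^{m/(m+1)}$ | Impossible for larger $s$ with statistical queries |
| Infinitely many values | $s\ll n^{1/2}$; or $r\ll n^{1/2}$ and $s\le n^{1-\gamma}$ | For Poisson, impossible when $s=n^{1-o(1)}$ |

In every row, root-$n$ intervals are impossible when both $r$ and $s$ exceed $\sqrt n$.

Our estimator uses the generalized scores of Bhattacharyya (1946). Projection on these scores was developed by Waterman and Lindsay (1996). Bonhomme, Jochmans and Weidner (2024, 2026) used it to obtain the higher-order orthogonality of Mackey, Syrgkanis and Zadik (2018) in likelihood models, and noted that it requires an invertible Bhattacharyya matrix. Their asymptotic theory concerns nuisance parameters of bounded dimension for each unit. Chetverikov, Sørensen and Tsyvinski (2026) give a different second-order correction, analyzed for linear regression. We apply the projection to the scalar linear predictor, so that only second moments of the covariates have to be inverted. Our lower bounds combine the second moment method, as in Cai and Guo (2017), with moment matching along a hidden direction, as in Diakonikolas, Kane and Stewart (2017). Xie and Huang (2026) give evidence of a different computational barrier, for dense contrasts in linear models.

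Section 2 sets out the model. Section 3 treats binary responses. Section 4 introduces the estimator and studies its optimality. Section 5 concludes, and all proofs are in the Appendix.

## 2 Background

### 2.1 Notation

We write $\|\cdot\|_q$ for the $\ell_q$ norm, $\|\cdot\|_0$ for the number of non-zero entries and $\mathbb P_n$ for the empirical mean. For a matrix, $\|\cdot\|_\infty$ is the largest absolute entry. Throughout, $p\ge n$ and
$$\lambda=\sqrt{\log p/n},\qquad \rho=s\log p/n .$$
Positive constants $c,C$ may change from line to line. "With high probability" means with probability tending to one. Asymptotic statements are uniform over the class of distributions concerned.

### 2.2 Generalized linear models

We observe $n$ independent copies of $(y,x)$ with $x\in\mathbb R^p$. One coordinate of $x$ may be constant. Given $x$, the response has density
$$f_u(y)=\exp\{yu-b(u)\},\qquad u=x^T\beta,$$
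with respect to a known measure whose support has $m+1$ points, $1\le m\le\infty$. Thus $m=1$ for logistic regression, $m$ is the number of trials for binomial regression, and $m=\infty$ for Poisson regression. We write $E_u$ for expectation under $f_u$. The target is $\beta_1$.

Fix either $\omega=b''$ or $\omega\equiv1$, and put
$$\Sigma=E\{\omega(u)xx^T\},\qquad\theta=\Sigma^{-1}e_1 .$$
For $\omega=b''$, $\theta$ is a row of the inverse information matrix. For $\omega\equiv1$, it is a row of the precision matrix of the covariates. All results cover both choices.

Let $J$ be a non-degenerate compact interval in the interior of the natural parameter space, and let $K$ be a sufficiently large constant. The class $\mathcal P$ consists of all distributions satisfying the following conditions.

- (C1) $\|x\|_\infty\le K$, and $a^Tx$ has sub-Gaussian norm at most $K$ for every unit vector $a$.
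- (C2) The smallest eigenvalue of $E(xx^T)$ is at least $1/K$.
- (C3) $x^T\beta\in J$ almost surely.
- (C4) $\|\beta\|_0\le s$ and $\|\theta\|_0\le r$.

Conditions (C1)–(C3) are essentially those of Xia, Nan and Li (2020) with a bounded sub-Gaussian norm. Most lower bounds also use a customary dimension condition.

- (C5) $s\to\infty$, $\rho\to0$, and $s\le p^{1/2-\gamma_0}$ for some $\gamma_0>0$.

Fix $\alpha<1/2$. An interval $CI$ is *honest* if $\liminf_n\inf_{\mathcal P}P(\beta_1\in CI)\ge1-\alpha$. It has *length at least $\ell_n$ on* $\mathcal Q\subset\mathcal P$ if $\liminf_n\sup_{\mathcal Q}P(|CI|\ge\ell_n)>0$.

### 2.3 De-biased lasso

The lasso is
$$\hat\beta\in\arg\min_{\beta'}\ \mathbb P_n\{b(x^T\beta')-yx^T\beta'\}+A_0\lambda\|\beta'\|_1 .\tag{1}$$
Its de-biased version is $\hat\beta_1+\mathbb P_n[\hat\theta^Tx\{y-b'(x^T\hat\beta)\}]$, where $\hat\theta$ estimates $\theta$ for $\omega=b''$. Suppose $\hat\beta$ and $\hat\theta$ come from independent data, and let $\delta=\beta-\hat\beta$. The leading terms of the bias are
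$$(\hat\theta-\theta)^T\Sigma\delta-\tfrac12E\{\theta^Tx\,b'''(u)(x^T\delta)^2\}.\tag{2}$$
Sparsity of $\theta$ helps with the first term. The second comes from the curvature of the link and can be of order $\|\delta\|_2^2\asymp\rho$.

## 3 The "binary response" scenario

For a binary response, no procedure can remove the curvature term in (2).

**Theorem 1.** *Consider logistic regression, assume (C5), and let $r\ge2$ be arbitrary.*

*(i) Every honest interval has length at least $c(n^{-1/2}+\rho)$ on $\mathcal P$. For $\omega\equiv1$, this holds even if $E(xx^T)$ is a known diagonal matrix.*

*(ii) There is an honest interval of length $C(n^{-1/2}+\rho)$. This part holds for every GLM, provided only that $\rho\to0$.*

**Remark 1.** Part (ii) follows the linearization of Guo et al. (2021) and is included for comparison. The new statement is (i). The minimax rate is the same for $r=2$ as for $r=p$, so sparsity of the inverse information matrix does not change the rate in logistic regression. The proof also shows that no test of $\beta_1=0$ has non-trivial minimax power at distance $c\rho$.

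## 4 The "multi-valued response" scenario

When $y$ takes more than two values, its higher powers carry information about curvature. Fix an integer $1\le k\le m$. Define
$$S_l(y;a)=\frac{\partial_a^lf_a(y)}{f_a(y)},\qquad S=(S_1,\dots,S_k)^T,\qquad H(a)=E_a(SS^T).$$
Each $S_l$ is a monic polynomial of degree $l$ in $y$. A non-zero polynomial of degree at most $k$ cannot vanish at $m+1$ points, so $H(a)$ is positive definite. Let $h(a)$ have entries $h_l(a)=l\,\omega^{(l-1)}(a)$ for $l=1,\dots,k$.

Let $J^+$ be a slightly larger compact interval, with $J$ in its interior, and let $\bar t$ be the point of $J^+$ nearest to $t$. Define a residual, a weight and a variance by
$$\psi(y;t)=(h^TH^{-1}S)(y;\bar t),$$
$$W(y;t)=\omega(\bar t)+\{(\omega',\dots,\omega^{(k)})H^{-1}S\}(y;\bar t),\qquad V_k=h^TH^{-1}h .$$
The purpose is that $E_u\psi(y;t)=\omega(u)(u-t)+O(|u-t|^{k+1})$, so the model behaves like a linear one up to order $k$. For $k=1$ and $\omega=b''$, $\psi$ is the ordinary residual. The quantity $V_k(a)$ is the Bhattacharyya bound of order $k$ for estimating $u\mapsto\omega(u)(u-a)$ at $u=a$.

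Split the data into $k+3$ folds of equal size, and let $\mathbb P_j$ be the mean over fold $j=0,\dots,k+2$. The estimator has four steps.

1. Compute the lasso $\beta^{(0)}$ in (1) on fold $0$.
2. For $j=1,\dots,k$, put $t=x^T\beta^{(j-1)}$ and $\beta^{(j)}=\beta^{(j-1)}+v_j$, where $v_j$ minimizes
$$\tfrac12\mathbb P_j\{\omega(\bar t)(x^Tv)^2\}-\mathbb P_j\{x^Tv\,\psi(y;t)\}+A_j\lambda\|v\|_1 .$$
Write $\check\beta=\beta^{(k)}$.
3. Put $\hat G=\mathbb P_{k+1}\{W(y;x^T\check\beta)xx^T\}$. As in Cai, Liu and Luo (2011), let $\hat\theta$ minimize $\|a\|_1$ subject to $\|\hat Ga-e_1\|_\infty\le\lambda'$, where $\lambda'=A(\lambda+\rho^{(k+1)/2})$.
4. Compute $\check\beta_1+\mathbb P_{k+2}\{\hat\theta^Tx\,\psi(y;x^T\check\beta)\}$.

Rotate the folds cyclically and average the results to obtain $\tilde b$; this is the cross-fitting of Chernozhukov et al. (2018). Let $\hat\sigma^2$ be the corresponding average of $\{\hat\theta^Tx\,\psi(y;x^T\check\beta)\}^2$. All the optimization problems are convex. The constants $A_0,\dots,A_k,A$ are chosen sufficiently large, in that order.

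### 4.1 Theoretical results

Put $\sigma_k^2=E\{(\theta^Tx)^2V_k(u)\}$.

**Theorem 2.** *Let $1\le k\le m$, $r\log p=o(\sqrt n)$ and $r\rho^{(k+1)/2}\to0$. Under (C1)–(C4), $\hat\sigma/\sigma_k\to1$ in probability, and*
$$\tilde b-\beta_1=\mathbb P_n\{\theta^Tx\,\psi(y;x^T\beta)\}+o_P(n^{-1/2})+R_n,$$
*where $|R_n|\le C\rho^{(k+1)/2}$ with high probability. In particular, if*
$$r\log p=o(\sqrt n)\quad\text{and}\quad s\log p=o(n^{k/(k+1)}),\tag{3}$$
*then $\sqrt n(\tilde b-\beta_1)/\hat\sigma\to N(0,1)$ in distribution.*

Under (3), $\tilde b\pm z_{\alpha/2}\hat\sigma/\sqrt n$ is therefore honest. One may then take $\lambda'=A\lambda$, so $s$ need not be known.

**Remark 2.** The condition on $r$ in (3) is that of van de Geer et al. (2014). The condition on $s$ improves from $\sqrt n/\log p$ to $n^{k/(k+1)}/\log p$. Steps 3 and 4 remove the curvature term in (2). Step 2 handles the first term, for which the Cauchy–Schwarz inequality alone would require $rs\log^2p=o(n)$.

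**Remark 3.** With $\omega\equiv1$, the sparsity condition concerns only the covariates, whatever the link. If $E(xx^T)$ is known, one may skip Steps 2 and 3 and use $\hat\theta=\theta$. The same proof then applies with no condition on $r$, and with $e_1$ replaced by any unit vector.

### 4.2 Optimality

Let $\mathcal P_0\subset\mathcal P$ consist of the distributions for which $\beta_1=0$ and $E(x_1\mid x_2,\dots,x_p)$ is linear. It includes designs with an intercept in which $x_1$ is independent of the other covariates. We evaluate lengths on $\mathcal P_0$, but always require honesty over all of $\mathcal P$.

A *statistical query procedure* (Feldman et al., 2017) adaptively chooses functions $\phi(y,x)\in[0,1]$. For each, it receives a number within $\max[1/n,\{E\phi(1-E\phi)/n\}^{1/2}]$ of $E\phi$. It must be honest for every admissible way of answering. Lower bounds in this model are the usual evidence of computational hardness.

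**Theorem 3.** *Let $r,s\ge3$.*

*(i) Under (C5), if $r\to\infty$, every honest interval has length at least $c\min\{\min(r,s)\log p/n,\ n^{-2/5}\}$ on $\mathcal P$.*

*(ii) If $m<\infty$, $s$ is bounded and $\rho\to0$, every honest interval has length at least $c\rho^{(m+1)/2}$ on $\mathcal P$.*

*(iii) Assume (C5), $m<\infty$ and $s/\log p\gg n^{m/(m+1)}$. Every honest statistical query procedure with at most $p^{c\log p}$ queries has, for some admissible answers, length at least $c(\rho/\log^2p)^{(m+1)/2}$ on $\mathcal P_0$.*

Part (i) shows that the condition on $r$ in (3) is necessary once $s\log p\gg\sqrt n$. Parts (ii) and (iii) match the remainder in Theorem 2 with $k=m$. The next theorem determines what unlimited computation can achieve on $\mathcal P_0$.

**Theorem 4.** *Let $r\ge2$.*

*(i) Assume (C5), $1\le k\le m$ and $s\log p\gg n^{k/(k+1)}$. For each interior point $a_0$ of $J$, there is a family $\mathcal Q\subset\mathcal P_0$ on which $\sigma_k\to\sigma_k^*=V_k(a_0)^{1/2}/\omega(a_0)$, with the following property. If an honest interval has $|CI|\le L/\sqrt n$ with high probability on $\mathcal Q$, then $L\ge2z_{\alpha/2}\sigma_k^*$.*

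*(ii) Assume (C5) and $m<\infty$. Every honest interval has length at least $c\rho^{(m+2)/2}$ on $\mathcal P_0$.*

*(iii) Let $1\le k\le m$, let $r$ be bounded and let $p$ be at most polynomial in $n$. Let $\varepsilon\to0$ satisfy $\varepsilon^2\ge n^\gamma(\rho+n^{-1/2})$ for some $\gamma>0$. There is an honest interval whose length on $\mathcal P_0$ is*
$$\{2z_{\alpha/2}\sigma_k+o_P(1)\}n^{-1/2}+O_P(\varepsilon^{k+2}).$$

**Remark 4.** Let $s\log p=n^a$ with $k/(k+1)<a<(k+1)/(k+2)$ and $k\le m$. By (i) and (iii), the best length on $\mathcal Q$ is asymptotically exactly $2z_{\alpha/2}\sigma^*_k/\sqrt n$. The efficiency bound thus moves through $V_1,V_2,\dots$ as $a$ grows.

**Remark 5.** For finite $m$, root-$n$ length on $\mathcal P_0$ is attainable up to the exponent $(m+1)/(m+2)$, while statistical query procedures stop at $m/(m+1)$. In logistic regression these exponents are $2/3$ and $1/2$. The interval in (iii) adds a worst-case bias bound, in the spirit of Armstrong, Kolesár and Kwon (2020). Computing it requires a non-convex maximization.

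### 4.3 Poisson regression

Write $\mu=e^a$. The derivatives of the Poisson density in $\mu$, divided by the density, are the Charlier polynomials. They span the same spaces as the $S_l$ and are orthogonal with variances $l!/\mu^l$. Hence
$$V_k=\mu+\sum_{l=2}^k\frac{\{(l-2)!\}^2}{l!\,\mu^{l-2}}\quad(\omega=b''),\qquad V_k=\sum_{l=1}^k\frac{(l-1)!}{l\,\mu^l}\quad(\omega\equiv1).$$
For $k=2$ and $\omega=b''$, the residual is
$$\psi=y-\mu+\frac{(y-\mu)^2-y}{2\mu},\qquad V_2=\mu+\tfrac12 .$$
This one extra term raises the admissible sparsity from $n^{1/2}$ to $n^{2/3}$.

For polynomial $p$, Theorem 2 gives root-$n$ intervals whenever $s\le n^{1-\gamma}$ and $r\log p=o(\sqrt n)$. Both series diverge as $k\to\infty$. Theorem 4(i) therefore excludes length $L/\sqrt n$, for every constant $L$, when $s=n^{1-o(1)}$.

A sparse $\theta$ arises naturally in this model. In the Gaussian-design Poisson example of Xia, Nan and Li (2020, Section 3.2), the Woodbury identity shows that the covariate block of the inverse information matrix is a multiple of the precision matrix of the covariates.

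## 5 Discussion

The value of a sparse inverse information matrix is governed by the response. With a binary response it leaves the minimax rate unchanged, so a better estimate of that matrix cannot repair de-biased lasso beyond square-root sparsity. With counts it allows almost the whole range of sparsity available in linear regression, at the price of a larger variance.

One case remains open. For $2\le m<\infty$, bounded $r$ and polynomial $p$, the worst-case length over $\mathcal P$ with unlimited computation lies between the orders $n^{-1/2}+\rho^{(m+2)/2}$ and $n^{-1/2}+\rho^{(m+1)/2}$. We have shown that the first is attained on $\mathcal P_0$, up to a factor $n^{o(1)}$. The second is optimal for statistical queries, up to logarithms. Our tuning constants are theoretical, and we have not studied finite-sample performance.

## Appendix: Lemmas and Proofs

Lemmas 1–4 serve the upper bounds, and Lemmas 5 and 6 the lower bounds. Expectations involving a new fold are conditional on the earlier folds. By (C1)–(C3), the eigenvalues of $\Sigma$ and the norm $\|\theta\|_2$ are bounded above and away from zero. All conditional moments of $y$ are bounded.

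**Lemma 1.** *Let $(a_i,v_i)$ be i.i.d., with $Ea_i^4\le C$, $v_i\in\mathbb R^N$, $N\le p^2$ and $\|v_i\|_\infty\le C$. Then $\|(\mathbb P_n-E)av\|_\infty\le C\lambda$ with high probability. For independent random signs $\zeta_i$, also $E\|\mathbb P_n\zeta av\|_\infty\le C\lambda$.*

**Proof.** Given the data, Hoeffding's inequality bounds the probability that $\|\mathbb P_n\zeta av\|_\infty>t$ by $2N\exp(-cnt^2/\mathbb P_na^2)$. Integration gives the second claim. By Chebyshev's inequality, $\mathbb P_na^2\le C$ with high probability. Each coordinate of $\mathbb P_nav$ has variance $o(\lambda^2)$, so symmetrization for probabilities (van der Vaart and Wellner, 1996, Lemma 2.3.7) gives the first claim. ∎

**Lemma 2.** *If $\rho\to0$, then with high probability $\|\hat\beta-\beta\|_2\le C\sqrt\rho$ and $\|\hat\beta-\beta\|_1\le Cs\lambda$.*

**Proof.** We follow Negahban et al. (2012). By Lemma 1, the gradient of the loss at $\beta$ has maximum norm at most $A_0\lambda/2$ with high probability. Let $D(v)\ge0$ be the loss at $\beta+v$ minus its tangent approximation at $\beta$. Any $v$ at which the penalized loss does not exceed its value at $\beta$ satisfies
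$$\|v\|_1\le4\sqrt s\|v\|_2,\qquad D(v)\le\tfrac32A_0\sqrt\rho\,\|v\|_2 .\tag{4}$$
These $v$ form a convex set containing zero. It therefore suffices to exclude $v=ta$, where $t=C_1\sqrt\rho$, $\|a\|_2=1$ and $\|a\|_1\le4\sqrt s$.

By (C1) and (C2), there is a constant $M$ with $E\min\{(a^Tx)^2,M^2\}\ge1/(2K)$ for all unit $a$. Since $b$ is convex and $b''\ge c$ near $J$, and since $Mt\to0$,
$$D(ta)\ge ct^2\,\mathbb P_n\min\{(a^Tx)^2,M^2\}.$$
By symmetrization, contraction and Lemma 1, this empirical mean is within $O_P(\sqrt s\lambda)=o_P(1)$ of its expectation, uniformly in $a$. Thus $D(ta)\ge ct^2$, which contradicts (4) for large $C_1$. ∎

**Lemma 3.** *For $u\in J$ and $t\in\mathbb R$,*
$$|E_u\psi(y;t)-\omega(u)(u-t)|+|E_uW(y;t)-\omega(u)|\le C|u-t|^{k+1}.$$
*The functions $\psi$ and $W$, and the Lipschitz constant of $\psi$ in $t$, are bounded by $C(1+|y|)^k$. Moreover, $E_u\psi(y;u)^2=V_k(u)\ge c$.*

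**Proof.** For $a\in J^+$ we have $E_aS=0$. For $1\le l\le k$,
$$\partial_u^lE_u\psi(y;a)\big|_{u=a}=E_a\{\psi(y;a)S_l(y;a)\}=h_l(a).$$
These are also the derivatives of $\omega(u)(u-a)$ at $u=a$. Likewise, $E_uW(y;a)$ and $\omega(u)$ agree to order $k$ at $u=a$. Taylor's theorem gives the bound for $t\in J^+$. For $t\notin J^+$ we have $|u-t|\ge c$, and the left side is at most $C(1+|u-t|)$. The other claims follow from smoothness and compactness. ∎

**Lemma 4.** *Under the conditions of Theorem 2, the following hold with high probability.*

*(a) For $j=0,\dots,k$, we have $\|\beta^{(j)}-\beta\|_2\le C\sqrt\rho$, $\|\beta^{(j)}-\beta\|_1\le Cs\lambda$ and*
$$\Sigma(\beta-\beta^{(j)})=v'+v'',\qquad\|v'\|_\infty\le C\lambda,\quad\|v''\|_2\le C\rho^{(j+1)/2}.$$

*(b) $\|\hat\theta-\theta\|_2\le C\sqrt r\lambda'$ and $\|\hat\theta-\theta\|_1\le Cr\lambda'$.*

**Proof.** (a) Lemma 2 gives the case $j=0$. For the induction step, put
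$$\delta=\beta-\beta^{(j-1)},\qquad\hat g=\mathbb P_j\{x\psi(y;t)\},\qquad\hat M=\mathbb P_j\{\omega(\bar t)xx^T\}.$$
By Lemmas 1 and 3, $\hat g-\Sigma\delta$ is a vector of maximum norm at most $C\lambda$ plus a vector of Euclidean norm at most $C\rho^{(k+1)/2}$. With the induction hypothesis, $\hat g=g'+g''$, where $\|g'\|_\infty\le B\lambda$ and $\|g''\|_2\le B\rho^{j/2}$ for a constant $B$.

Let $\mathcal K=\{a:\|a\|_2\le1,\ \|a\|_1\le\sqrt s\}$. With high probability,
$$\sup_{a,a'\in\mathcal K}|a^T(\hat M-\Sigma)a'|\le C\sqrt\rho .\tag{5}$$
Indeed, $E\hat M-\Sigma$ has spectral norm at most $C\|\delta\|_2$. For $s$-sparse $a$ and $a'$, Bernstein's inequality over a net of size $e^{Cs\log p}$ bounds the contribution of $\hat M-E\hat M$ by $C\sqrt\rho$. Finally, $\mathcal K$ lies in twice the convex hull of the $s$-sparse vectors of the unit ball (Plan and Vershynin, 2013, Lemma 3.1).

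Take $A_j\ge2B$. Any $v$ at which the objective in Step 2 is non-positive satisfies
$$\tfrac12v^T\hat Mv+B\lambda\|v\|_1\le B\rho^{j/2}\|v\|_2 .$$
Hence $\|v\|_1\le\sqrt s\|v\|_2$, and (5) gives $\|v\|_2\le C\rho^{j/2}$. A minimizer $v_j$ thus exists, and the two norm bounds follow. Now write
$$\Sigma(\delta-v_j)=(\Sigma\delta-\hat g)+(\hat g-\hat Mv_j)+(\hat M-\Sigma)v_j .$$
The first term was bounded above. The second has maximum norm at most $A_j\lambda$ by the optimality conditions. By (5), the $s$ largest entries of the third have Euclidean norm at most $C\rho^{(j+1)/2}$. Its remaining entries are then at most $C\rho^{(j+1)/2}/\sqrt s\le C\lambda$ in size.

(b) Lemmas 1 and 3 bound both $\|\hat G-\Sigma\|_\infty$ and $\|(\hat G-\Sigma)\theta\|_\infty$ by $C(\lambda+\rho^{(k+1)/2})$. So $\theta$ is feasible, and $v=\hat\theta-\theta$ satisfies $\|v\|_1\le2\sqrt r\|v\|_2$. Therefore
$$c\|v\|_2^2\le v^T\Sigma v\le\|v\|_1\|\hat Gv\|_\infty+\lambda'\|v\|_1^2\le4\sqrt r\lambda'\|v\|_2+4r\lambda'\|v\|_2^2 .$$
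The claim follows because $r\lambda'\to0$. ∎

We now prepare the lower bounds. Fix $k\ge1$, an interior point $a_0$ of $J$, and $c_0>0$ with $a_0\pm6c_0\in J$. For $|u-a_0|\le c_0$ and $l\le k+1$,
$$|\partial_u^lf_u|\le F:=C(1+|y|)^{k+1}e^{c_0|y|}f_{a_0},\qquad f_u\ge F_-:=ce^{-c_0|y|}f_{a_0}.$$
Both $F^2/F_-$ and $F^3/F_-^2$ are integrable.

Let $\xi$ be either uniform on $[-\sqrt3,\sqrt3]$ or a standardized sum of $s'\to\infty$ independent random signs. The matrix with entries $E(\xi^{i+j}1_{|\xi|\le1})$, $0\le i,j\le k+1$, has a positive definite limit. Hence there are uniformly bounded functions $\eta_0,\dots,\eta_{k+1}$, supported on $[-1,1]$, with
$$E\{\eta_i(\xi)\xi^j\}=1_{i=j},\qquad0\le i,j\le k+1 .$$
For $\varepsilon\to0$, define
$$g_0=1_{|\varepsilon\xi|\le c_0/4}+\sum_{l=0}^2E(\xi^l1_{|\varepsilon\xi|>c_0/4})\,\eta_l .$$
This is a density with respect to the law of $\xi$, and under it $\xi$ has mean zero and variance one. Also, $E(g_0-1)^2$ is smaller than any power of $\varepsilon$. Put $q_0=E(g_0f_{a_0+\varepsilon\xi})$. Define $\kappa=O(\varepsilon)$ by $E\{g_0\,\omega(a_0+\varepsilon\xi)(\varepsilon\xi-\kappa)\}=0$.

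**Lemma 5.** *Let $|\Delta|\le c\varepsilon^k$ with $c$ small. Suppose that either (A) $k\le m$, or (B) $k=m+1<\infty$ and $a_0$ lies outside a finite exceptional set. Then there is a density*
$$g=g_0+\sum_{l=1}^kt_l\eta_l,\qquad|t_l|\le C|\Delta|\varepsilon^{-l},$$
*such that, with $u=a_0+\Delta+\varepsilon\xi$,*
$$E\{g\,\omega(u)(\varepsilon\xi-\kappa)\}=0 .\tag{6}$$
*In case (B), $q=E(gf_u)$ equals $q_0$. In case (A),*
$$\Big|q-q_0-\Delta\frac{\omega(a_0)}{V_k(a_0)}\psi(\cdot\,;a_0)f_{a_0}\Big|\le C|\Delta|\varepsilon F .$$

**Proof.** Assume $\Delta\ne0$, and write $t_l=\Delta\,l!\,\varepsilon^{-l}(\tau_l-1_{l=1})$. For bounded $\tau$ and small $c$, $g$ is a density lying between $1/2$ and $2$ on the support of $g_0$. For a smooth function $\Phi$, put
$$\mathcal D_\tau\Phi=\Delta^{-1}\big[E\{g\Phi(a_0+\Delta+\varepsilon\xi)\}-E\{g_0\Phi(a_0+\varepsilon\xi)\}\big].$$
Let $\|\Phi\|$ bound the derivatives of $\Phi$ of order at most $k+1$ within distance $c_0$ of $a_0$. Taylor's theorem gives
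$$E\{\eta_l\Phi(a_0+\Delta+\varepsilon\xi)\}=\varepsilon^l\Phi^{(l)}(a_0+\Delta)/l!+O(\varepsilon^{k+1}\|\Phi\|).$$
The shift by $\Delta$ in the $g_0$ part contributes $\Phi'(a_0)+O(\varepsilon\|\Phi\|)$ to $\mathcal D_\tau\Phi$. Hence $\mathcal D_\tau\Phi$ is affine in $\tau$, and
$$\mathcal D_\tau\Phi=\sum_{l=1}^k\tau_l\Phi^{(l)}(a_0)+O\{\varepsilon(1+\|\tau\|_1)\|\Phi\|\}.\tag{7}$$
With $\Phi_0(u)=\omega(u)(u-a_0-\kappa)$, equation (6) reads $\mathcal D_\tau\Phi_0=E\{g\,\omega(u)\}$. This is an affine equation in $\tau$ whose coefficients are within $O(\varepsilon)$ of those of
$$h(a_0)^T\tau=\omega(a_0).\tag{8}$$

In case (A), $\tau^*=(\omega H^{-1}h/V_k)(a_0)$ solves (8). Since $h_1>0$, changing $\tau_1^*$ by $O(\varepsilon)$ solves (6) exactly. Now apply (7) to $\Phi(u)=f_u(y)$.

In case (B), let $y_0<\dots<y_m$ be the support points. We impose (6) together with $\mathcal D_\tau f_\cdot(y_j)=0$ for $j=1,\dots,m$. The equation for $j=0$ then holds as well, since $q$ and $q_0$ are both densities. These are $m+1$ affine equations in $m+1$ unknowns. They have a bounded solution if the limiting system is non-singular.

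Suppose that $\tau$ solves the homogeneous limiting system. The functional $\Phi\mapsto\sum_l\tau_l\Phi^{(l)}(a_0)$ can be written as $\Phi\mapsto\{U(\partial)(e^b\Phi)\}(a_0)$, for a polynomial $U$ of degree at most $m+1$. It annihilates $e^{y_ju-b(u)}$ for $j=1,\dots,m$, and also for $j=0$ because it annihilates constants. So $U$ is a multiple of $\Pi(y)=\prod_j(y-y_j)$. The functional also annihilates $\omega(u)(u-a_0)$, and
$$\big[\Pi(\partial)\{(u-a_0)\omega e^b\}\big](a_0)=\{\Pi'(\partial)(\omega e^b)\}(a_0).$$
Thus $\tau=0$ unless the analytic function $\Pi'(\partial)(\omega e^b)$ vanishes at $a_0$.

If this function vanished identically, $\omega e^b$ would be a combination of exponentials $e^{y'u}$ over the roots $y'$ of $\Pi'$. These roots are real and simple, and none is a support point. But as $u\to-\infty$, $\omega e^b$ is asymptotic to a multiple of $e^{y_0u}$ when $\omega\equiv1$, and of $e^{y_1u}$ when $\omega=b''$. This is a contradiction, so the function has finitely many zeros in $J$. ∎

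Next let $T\subset\{1,\dots,p-2\}$ have size $s'\le s-2$, with $s'\to\infty$. For $z\in\{\pm1\}^{p-2}$, put $\xi_T=\sum_{j\in T}z_j/\sqrt{s'}$. Define a distribution $P_T$ as follows.

- The variable $w$ is a random sign.
- Given $w$, the vector $z$ has density $g_w(\xi_T)$ with respect to the uniform law. Here $g_w=g_0+\sum_{l=1}^kt_{w,l}\eta_l$ lies between $1/2$ and $2$ on the support of $g_0$.
- Given $(w,z)$, the response has density $f_u$ with $u=a_w+\varepsilon_w\xi_T$, where $|a_w-a_0|\le C\varepsilon$ and $0\le\varepsilon_w\le2\varepsilon$.

Let $Q$ give $(w,y)$ the same law as $P_T$ does, with $z$ uniform and independent of $(w,y)$. It does not depend on $T$. Put $\ell_T=dP_T/dQ$, and let $\bar P$ be the average of $P_T^n$ over $T$.

**Lemma 6.** *Assume (C5), $|t_{w,l}|\le C\varepsilon$ for $l<k$, and $|t_{w,k}|\le t$.*

*(a) The vector $x=(w,1,R_wz)$, with $R_w\in\{1,2\}$, satisfies (C1) and (C2). Also $u\in J$.*

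*(b) With $N=|T\cap T'|$,*
$$0\le E_Q(\ell_T\ell_{T'})-1\le C\{\varepsilon^2N/s'+t^2(N/s')^k\}.$$

*(c) If $t\le C\varepsilon$ and $\varepsilon^2\le cs'\log p/n$ with $c$ small, the total variation distance between $\bar P$ and $Q^n$ tends to zero.*

**Proof.** (a) The density of $z$ is at most $2$, which gives (C1). It is at least $1/2$ outside a set of uniform measure $o(1)$. With bounded fourth moments, this gives (C2). The truncation in $g_0$ gives $|u-a_0|\le c_0$.

(b) Let $q_w\ge F_-$ be the density of $y$ given $w$, so that $\ell_T=g_wf_u/q_w$. For fixed $(w,y)$, this is a symmetric function of $(z_j)_{j\in T}$ with mean one. Expand it in the products $\prod_{j\in I}z_j$. Let $B_l$ be the sum of the squared coefficients with $|I|=l$, averaged over $(w,y)$. By symmetry,
$$E_Q(\ell_T\ell_{T'})-1=\sum_{l\ge1}B_l\binom Nl\Big/\binom{s'}l\le\sum_{l\ge1}B_l(N/s')^l .$$
Decompose
$$\ell_T=\frac{f_{a_0}}{q_w}+\frac{t_{w,k}\eta_kf_{a_0}}{q_w}+\frac{(g_w-t_{w,k}\eta_k-1)f_{a_0}+g_w(f_u-f_{a_0})}{q_w}.$$
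The first term does not involve $z$. The third has squared $L_2(Q)$ norm at most $C\varepsilon^2$, and the second at most $Ct^2$. The second has no component of degree $l<k$, because the elementary symmetric polynomial of degree $l$ in $(z_j)_{j\in T}$ is a polynomial of degree $l$ in $\xi_T$. This proves (b).

(c) For independent uniform $T,T'$, part (b) gives
$$1+\chi^2(\bar P,Q^n)\le E\exp(Cn\varepsilon^2N/s')\le Ep^{CcN}.$$
The moment generating function of the hypergeometric variable $N$ is bounded by that of the corresponding binomial (Hoeffding, 1963, Theorem 4). So the right side is at most $\exp(2s^2p^{Cc-1})$, which tends to one when $Cc<2\gamma_0$. ∎

We use the following fact repeatedly. Suppose two mixtures of product measures from $\mathcal P$ have $\beta_1=0$ and $\beta_1=\Delta$, and total variation distance $d$. Under the first, an honest interval contains both values with probability at least $1-2\alpha-d-o(1)$.

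**Proof of Theorem 1.** (i) Take $a_0\ne0$, so that $b'''(a_0)\ne0$. Let $R_1=1$, $R_{-1}=2$ and $x=(w,1,R_wz)$. Let $Q$ be the model with $z$ uniform and $\beta=(0,a_0,0,\dots,0)$. Its matrix $\Sigma$ is diagonal. Changing $\beta_1$ to $cn^{-1/2}$ keeps $\|\theta\|_0\le2$ and gives a Kullback–Leibler divergence of at most $Cc^2$ for the sample. This proves the bound $cn^{-1/2}$.

For the bound $c\rho$, take $k=1$, $s'=s-2$, $\varepsilon^2=cs'\log p/n$ and $\varepsilon_w=R_w\varepsilon$. For $a$ near $a_0$, choose $t$ so that $g=g_0+t\eta_1$ satisfies $E\{g\,\omega(a+\varepsilon_w\xi)\xi\}=0$. This equation is linear in $t$, and it gives $t=-\varepsilon_w\omega'(a)/\omega(a)+O(\varepsilon^2)$. Since $E(g\xi)=t$ and $E(g\xi^2)=1$,
$$E\{g\,b'(a+\varepsilon_w\xi)\}=b'(a)+\varepsilon_w^2\Big(\frac{b'''}2-\frac{b''\omega'}\omega\Big)(a)+O(\varepsilon^3).$$
By the intermediate value theorem, this equals $b'(a_0)$ at a point
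$$a_w=a_0+\varepsilon_w^2\Big(\frac{\omega'}\omega-\frac{b'''}{2b''}\Big)(a_0)+O(\varepsilon^3).$$
For both choices of $\omega$, the bracket is $\pm b'''/(2b'')$ and is non-zero at $a_0$.

The resulting $P_T$ is a logistic model with coefficient $\varepsilon/\sqrt{s'}$ on each covariate in $T$. It has $\beta_1=(a_1-a_{-1})/2$, so $|\beta_1|\ge c\rho$. By symmetry in $j\in T$, we have $E\{\omega(u)z_j\mid w\}=0$ for all $j$. Hence $\theta$ is supported on the first two coordinates, and $P_T\in\mathcal P$.

A binary variable is determined in law by its mean. The reference measure of Lemma 6 is therefore exactly the model $Q$ above, and Lemma 6(c) gives the bound. If $\omega\equiv1$, then $t=0$. The identities $E(g_0\xi)=0$ and $E(g_0\xi^2)=1$ then show that $E(xx^T)$ is the same under $P_T$ and $Q$.

(ii) Compute $\hat\beta$ on half of the data, and put $\delta=\beta-\hat\beta$. Let $\mathbb P'$ be the mean over the other half, and $\hat\Sigma=\mathbb P'xx^T$. Let $\hat a$ minimize $a^T\hat\Sigma a$ subject to $\|\hat\Sigma a-e_1\|_\infty\le A\lambda$. By Lemma 1, $\{E(xx^T)\}^{-1}e_1$ is feasible with high probability, and so $\hat a^T\hat\Sigma\hat a\le C$.

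Use $\hat\beta_1+\mathbb P'\{\hat a^Tx\,\psi(y;x^T\hat\beta)\}$, with $\psi$ defined for $k=1$ and $\omega\equiv1$. Given $\hat\beta$ and the covariates, its variance is at most $C/n$. By Lemmas 2 and 3, its bias is, with high probability, at most
$$A\lambda\|\delta\|_1+C(\hat a^T\hat\Sigma\hat a)^{1/2}\{\mathbb P'(x^T\delta)^4\}^{1/2}\le C\rho .$$
Chebyshev's inequality gives the interval. ∎

**Proof of Theorem 2.** Consider one rotation. Put $\delta=\beta-\check\beta$, $Z=\hat\theta^Tx\,\psi(y;x^T\check\beta)$ and $Z_0=\theta^Tx\,\psi(y;u)$. By Lemmas 3 and 4,
$$E(Z-Z_0)^2\le C(\|\hat\theta-\theta\|_2^2+\|\delta\|_2^2)=o_P(1).$$
Hence $(\mathbb P_{k+2}-E)(Z-Z_0)=o_P(n^{-1/2})$, and $\hat\sigma^2-\sigma_k^2=o_P(1)$.

We have $EZ_0=0$ and $\theta^T\Sigma\delta=\delta_1$. Lemma 3 therefore gives
$$\check\beta_1+EZ-\beta_1=(\hat\theta-\theta)^T\Sigma\delta+O(\rho^{(k+1)/2}).$$
By Lemma 4, the first term on the right is at most
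$$Cr\lambda'\lambda+C\sqrt r\lambda'\rho^{(k+1)/2}=O(r\lambda^2)+o(\rho^{(k+1)/2}),$$
and $r\lambda^2=o(n^{-1/2})$. Averaging over rotations gives the expansion. Since $Z_0$ has bounded moments and $\sigma_k\ge c$, Lyapunov's theorem gives the normal limit. ∎

The remaining lower bounds use the following *standard family*. Take $x=(w,1,z)$, $s'=s-2$ and $u=a_0+\Delta w+\varepsilon\xi_T$. Let $g_w$ come from Lemma 5 with shift $w\Delta$. Write $P_{T,\Delta}$, $Q_\Delta$ and $\bar P_\Delta$ for the measures in Lemma 6.

These models have $\|\theta\|_0\le2$. To see this, put $\bar w=E\{\omega(u)w\}/E\omega(u)$. By (6) and symmetry, for $j\in T$,
$$E\{\omega(u)(w-\bar w)z_j\}=\frac{\kappa}{\varepsilon\sqrt{s'}}E\{\omega(u)(w-\bar w)\}=0 .$$
The same expectation vanishes for $j\notin T$ by independence. So $\theta^Tx$ is proportional to $w-\bar w$, and $P_{T,\Delta}\in\mathcal P$. For $\Delta=0$, $w$ is independent of $z$, and $P_{T,0}\in\mathcal P_0$.

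**Proof of Theorem 3.** (i) Take $k=1$, $s'=\min(r,s)-2$, $\varepsilon^2=\min(cs'\log p/n,\,n^{-2/5})$ and $\Delta=\varepsilon^2$. Modify the standard family by using $g_w=g_0-w\varepsilon\eta_1$. Equation (6) is not needed, because $\theta$ is supported on $w$, the intercept and $T$.

This choice is $\tau=0$ in (7), so $|q_w-q_0|\le C\varepsilon^3F$. Hence $\chi^2(Q_\Delta,Q_0)\le C\varepsilon^6=o(1/n)$. By Lemma 6(c), $\bar P_\Delta$ and $\bar P_0$ are asymptotically indistinguishable.

(ii) Apply Lemma 5(B) with uniform $\xi$, weight $\omega\equiv1$, $\varepsilon^2=c\log p/n$ and shifts $w\Delta$, where $\Delta=c\varepsilon^{m+1}$. Here $g_0=1$ and $\kappa=0$, so $E(g_w\xi)=0$.

Divide the coordinates of $z$ into two blocks, each of size at least $p/3$. Given $w$, let the coordinates be independent. Those in the first block have the law of $\xi$, and those in the second have density $g_w$ with respect to that law. For $j$ in the first block, let $P_j$ have $u=a_0+\varepsilon z_j$. For $j$ in the second, let it have $u=a_0+\Delta w+\varepsilon z_j$.

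The coordinates are bounded and conditionally centered, so (C1)–(C3) hold. For either choice of $\omega$, $\theta$ is supported on $(w,1,z_j)$.

Under every $P_j$, the density of $y$ given $w$ is $q_0$. Let $Q$ have the same design, with $y\sim q_0$ independent of it. The ratios $\ell_j=f_u/q_0$ are conditionally independent given $(w,y)$, with conditional mean one. Also $E_Q\ell_j^2\le1+C\varepsilon^2$. The uniform mixture of $P_j^n$ over either block therefore has $\chi^2$ divergence from $Q^n$ at most $3p^{-1}e^{Cn\varepsilon^2}$, which tends to zero for small $c$. The result follows because $\Delta\asymp\rho^{(m+1)/2}$.

(iii) Use the standard family in case (B), with $D=\lceil\log p\rceil$, $\varepsilon^2=cs'/(nD)$ and $\Delta=c\varepsilon^{m+1}$. Then $Q_\Delta=Q_0=Q$. We use the correlation argument of Feldman et al. (2017), separately for $P_T=P_{T,0}$ and for $P_T=P_{T,\Delta}$.

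By Lemma 6(b), $E_Q(\ell_T\ell_{T'})-1$ is always at most $C$. It is at most $1/(8n)$ when $N\le D$. Moreover,
$$P(N>D)\le\{s^2/(p-2)\}^D\le p^{-\gamma_0D}.$$

Fix a query $\phi$, and put $\bar\phi=E_Q\phi$ and $d=\tfrac12\{\bar\phi(1-\bar\phi)/n\}^{1/2}$. Let $\pi$ be the fraction of sets $T$ with $E_{P_T}\phi-\bar\phi>d$. If $\pi>0$, average $\ell_T-1$ over those sets and apply the Cauchy–Schwarz inequality to get
$$\frac1{4n}\le\frac1{8n}+\frac{Cp^{-\gamma_0D}}{\pi^2}.$$
Thus $\pi\le p^{-\gamma_0D/3}$ for large $n$. The same holds for deviations below $-d$.

If $d'=|E_{P_T}\phi-\bar\phi|\le d$, then $4nd'^2\le E_{P_T}\phi\,(1-E_{P_T}\phi)+d'$. It follows that $\bar\phi$ is an admissible answer under $P_T$.

Run the procedure with the answers $E_Q\phi$, and suppose it makes at most $p^{\gamma_0D/4}$ queries. For all but a fraction $o(1)$ of the sets $T$, every answer is admissible under both $P_{T,0}$ and $P_{T,\Delta}$. Honesty then forces the output to contain both $0$ and $\Delta$ with probability at least $1-2\alpha-o(1)$. Finally, $\Delta\asymp(\rho/\log^2p)^{(m+1)/2}$. ∎

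**Proof of Theorem 4.** For (i) and (ii), use the standard family with $\varepsilon^2=cs'\log p/n$.

(i) Let $\mathcal Q$ consist of the $P_{T,0}$. On it $\theta=e_1/E\omega(u)$, so $\sigma_k\to\sigma_k^*$. For fixed $t$, put $\Delta=t/\sqrt n=o(\varepsilon^{k+1})$. By Lemmas 5(A) and 6(c), $\bar P_\Delta$ and $Q_\Delta^n$ are at total variation distance $o(1)$. Moreover,
$$\frac{dQ_\Delta}{dQ_0}=1+\frac t{\sqrt n}\Big\{w\,\frac{\omega(a_0)\psi(y;a_0)f_{a_0}(y)}{V_k(a_0)q_0(y)}+O\Big(\frac{\varepsilon F}{F_-}\Big)\Big\}.$$
Under $Q_0$, the expression in braces has mean zero and bounded third absolute moment. Its variance tends to $(\sigma_k^*)^{-2}$ by dominated convergence. The experiments $Q^n_{t/\sqrt n}$ are therefore locally asymptotically normal with this information.

By contiguity, $|CI|\le L/\sqrt n$ with high probability under each of them. By honesty, for every $t$ the midpoint of $CI$ misses $t/\sqrt n$ by more than $L/(2\sqrt n)$ with probability at most $\alpha+o(1)$.

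The local asymptotic minimax theorem (van der Vaart and Wellner, 1996, Theorem 3.11.5) bounds the supremum over $t$ of these limiting error probabilities from below by $P\{|N(0,\sigma_k^{*2})|>L/2\}$. Hence $L\ge2z_{\alpha/2}\sigma_k^*$.

(ii) Use case (B) with $\Delta=\varepsilon^{m+2}$. Then $Q_\Delta=Q_0$ and all $|t_{w,l}|\le C\varepsilon$. Lemma 6(c) applies to both $\bar P_0$ and $\bar P_\Delta$.

(iii) Use $\lfloor n/\log n\rfloor$ observations to compute $\tilde b$ and one pair $(\check\beta,\hat\theta)$. Replace the first entry of $\check\beta$ by $\tilde b$, and put $\delta=\beta-\check\beta$. By Lemma 4 and Theorem 2, with high probability,
$$|\delta_1|\le\varepsilon^2,\qquad\|\delta\|_2\le n^{-\gamma/3}\varepsilon,\qquad\|\delta\|_1\le\sqrt s\,\varepsilon,$$
$$\|\hat\theta-\theta\|_2\le(\log n)^C(n^{-1/2}+\rho^{(k+1)/2})\le\varepsilon .$$
By (C1), with high probability $|x_i^T\delta|\le\varepsilon$ for all remaining observations. Let $\mathbb P'$ be their empirical mean.

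For $a\in J^+$ and small $d$, put $\Psi(a,d)=E_{a+d}\psi(y;a)-\omega(a+d)d$. By the proof of Lemma 3, this is $d^{k+1}$ times a smooth function. Let $\Gamma(t,d)=\Psi(\bar t,[d])$, where $[d]$ truncates $d$ to $[-\varepsilon,\varepsilon]$. Then $|\Gamma|\le C\varepsilon^{k+1}$. Its Lipschitz constants are at most $C\varepsilon^{k+1}$ in $t$ and $C\varepsilon^k$ in $d$. Define
$$b^*=\check\beta_1+\mathbb P'\{\hat\theta^Tx\,\psi(y;x^T\check\beta)\},$$
$$\hat B=\sup_{\|v\|_1\le\sqrt s\varepsilon,\ |v_1|\le\varepsilon^2}\big|\mathbb P'\{\hat\theta^Tx\,\Gamma(x^T\check\beta,x^Tv)\}\big|.$$
Our interval is $b^*\pm(z_{\alpha/2}\hat\sigma/\sqrt n+\hat B+\varepsilon^{k+2})$, with $\hat\sigma$ computed from the remaining observations.

To prove honesty, abbreviate $\psi=\psi(y;x^T\check\beta)$. With high probability,
$$b^*-\beta_1=\mathbb P'[\hat\theta^Tx\{\psi-E(\psi\mid x)\}]+\mathbb P'\{\hat\theta^Tx\,\Gamma(x^T\check\beta,x^T\delta)\}+\big[\mathbb P'\{\hat\theta^Tx\,\omega(u)x^T\delta\}-\delta_1\big].$$
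As in Theorem 2, the first term is $\mathbb P'Z_0+o_P(n^{-1/2})$, and $\hat\sigma$ is consistent. The second is at most $\hat B$ in size. The third has variance $o_P(1/n)$ and mean $(\hat\theta-\theta)^T\Sigma\delta=o_P(n^{-1/2}+\varepsilon^{k+2})$. So the interval is honest over $\mathcal P$.

It remains to show that $\hat B=O_P(\varepsilon^{k+2})$ on $\mathcal P_0$. Replacing $\hat\theta$ by $\theta$ changes $\hat B$ by $O_P(\varepsilon^{k+2})$. By symmetrization, contraction and Lemma 1, replacing $\mathbb P'$ by $E$ then changes it by
$$O_P(\varepsilon^k\cdot\sqrt s\,\varepsilon\cdot\lambda)=O_P(\varepsilon^{k+1}\sqrt\rho)=O_P(\varepsilon^{k+2}).$$
On $\mathcal P_0$, both $|\check\beta_1|$ and $|v_1|$ are at most $\varepsilon^2$. Setting them to zero changes $\Gamma$ by at most $C\varepsilon^{k+2}$, and makes it a function of $(x_2,\dots,x_p)$ alone.

Finally, on $\mathcal P_0$ the weight $\omega(u)$ does not involve $x_1$. So $\theta^Tx$ is proportional to $x_1-E(x_1\mid x_2,\dots,x_p)$, and the remaining expectation is zero. ∎

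## References

Armstrong, T. B., Kolesár, M. and Kwon, S. (2020). Bias-aware inference in regularized regression models. arXiv:2012.14823.

Bellec, P. C. and Zhang, C.-H. (2022). De-biasing the lasso with degrees-of-freedom adjustment. *Bernoulli*, 28.

Bhattacharyya, A. (1946). On some analogues of the amount of information and their use in statistical estimation. *Sankhyā*, 8.

Bonhomme, S., Jochmans, K. and Weidner, M. (2024). A Neyman-orthogonalization approach to the incidental parameter problem in likelihood models. arXiv:2412.10304.

Bonhomme, S., Jochmans, K. and Weidner, M. (2026). Orthogonal moments in likelihood models. arXiv:2609.31561.

Bradic, J., Chernozhukov, V., Newey, W. K. and Zhu, Y. (2019). Minimax semiparametric learning with approximate sparsity. arXiv:1912.12213.

Bradic, J., Fan, J. and Zhu, Y. (2022). Testability of high-dimensional linear models with nonsparse structures. *Annals of Statistics*, 50.

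Cai, T. T. and Guo, Z. (2017). Confidence intervals for high-dimensional linear regression: minimax rates and adaptivity. *Annals of Statistics*, 45.

Cai, T. T., Guo, Z. and Ma, R. (2023). Statistical inference for high-dimensional generalized linear models with binary outcomes. *Journal of the American Statistical Association*, 118.

Cai, T. T., Liu, W. and Luo, X. (2011). A constrained $\ell_1$ minimization approach to sparse precision matrix estimation. *Journal of the American Statistical Association*, 106.

Candès, E., Fan, Y., Janson, L. and Lv, J. (2018). Panning for gold: model-X knockoffs for high dimensional controlled variable selection. *Journal of the Royal Statistical Society B*, 80.

Chernozhukov, V., Chetverikov, D., Demirer, M., Duflo, E., Hansen, C., Newey, W. and Robins, J. (2018). Double/debiased machine learning for treatment and structural parameters. *Econometrics Journal*, 21.

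Chetverikov, D., Sørensen, J. R.-V. and Tsyvinski, A. (2026). Triple/double-debiased lasso. arXiv:2603.20134.

Diakonikolas, I., Kane, D. M. and Stewart, A. (2017). Statistical query lower bounds for robust estimation of high-dimensional Gaussians and Gaussian mixtures. *Proceedings of FOCS*.

Feldman, V., Grigorescu, E., Reyzin, L., Vempala, S. and Xiao, Y. (2017). Statistical algorithms and a lower bound for detecting planted cliques. *Journal of the ACM*, 64.

Guo, Z., Rakshit, P., Herman, D. S. and Chen, J. (2021). Inference for the case probability in high-dimensional logistic regression. *Journal of Machine Learning Research*, 22.

Hoeffding, W. (1963). Probability inequalities for sums of bounded random variables. *Journal of the American Statistical Association*, 58.

Javanmard, A. and Montanari, A. (2014). Confidence intervals and hypothesis testing for high-dimensional regression. *Journal of Machine Learning Research*, 15.

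Javanmard, A. and Montanari, A. (2018). Debiasing the lasso: optimal sample size for Gaussian designs. *Annals of Statistics*, 46.

Mackey, L., Syrgkanis, V. and Zadik, I. (2018). Orthogonal machine learning: power and limitations. *Proceedings of ICML*.

Negahban, S., Ravikumar, P., Wainwright, M. J. and Yu, B. (2012). A unified framework for high-dimensional analysis of M-estimators with decomposable regularizers. *Statistical Science*, 27.

Ning, Y. and Liu, H. (2017). A general theory of hypothesis tests and confidence regions for sparse high dimensional models. *Annals of Statistics*, 45.

Plan, Y. and Vershynin, R. (2013). One-bit compressed sensing by linear programming. *Communications on Pure and Applied Mathematics*, 66.

Sur, P. and Candès, E. J. (2019). A modern maximum-likelihood theory for high-dimensional logistic regression. *Proceedings of the National Academy of Sciences*, 116.

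van de Geer, S., Bühlmann, P., Ritov, Y. and Dezeure, R. (2014). On asymptotically optimal confidence regions and tests for high-dimensional models. *Annals of Statistics*, 42.

van der Vaart, A. W. and Wellner, J. A. (1996). *Weak Convergence and Empirical Processes*. Springer.

Waterman, R. P. and Lindsay, B. G. (1996). Projected score methods for approximating conditional scores. *Biometrika*, 83.

Xia, L., Nan, B. and Li, Y. (2020). A revisit to de-biased lasso for generalized linear models. arXiv:2006.12778.

Xie, J. and Huang, D. (2026). Linear functional testing with general loadings in sparse regression: separation rates and computational barriers. arXiv:2605.21360.

Zhang, C.-H. and Zhang, S. S. (2014). Confidence intervals for low dimensional parameters in high dimensional linear models. *Journal of the Royal Statistical Society B*, 76.
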